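\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\col}{col}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Virtual Private Network Design with Restricted Pairs]{Nearly Logarithmic Hardness of Virtual Private Network Design with Restricted Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
In Virtual Private Network Design (VPND), one fixes a path between every two terminals of a network and reserves enough capacity to carry all traffic that respects a given bound at each terminal. When every terminal may talk to every other, the problem is well understood. Goyal, Olver and Shepherd~\cite{GOS13} proved that some optimal solution is a tree, so the algorithms of Fingerhut, Suri and Turner~\cite{FST} and of Gupta, Kleinberg, Kumar, Rastogi and Yener~\cite{GKKRY} solve it exactly. Fiorini, Oriolo, Sanit\`a and Theis~\cite{FOST} extended the tree routing property to concave costs and obtained a constant approximation factor in that setting. A constant factor is also known when the terminals are split into senders and receivers~\cite{GKPR}.

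This paper asks whether a constant factor is still possible when only some pairs of terminals communicate. We call this the masked Virtual Private Network Design (mVPND) problem. It is the basic case of the capped hose model of Fr\'echette, Shepherd, Thottan and Winzer~\cite{FSTW}, in which every pair has its own traffic bound. Bosman and Olver~\cite{BO} solved special cases, such as the one where each terminal has two partners. In general, the best known approximation factor is $O(\log n)$ on networks with $n$ vertices. This bound is due to Gupta (see~\cite{GOS11}). It uses random tree embeddings~\cite{FRT} and holds for Robust Network Design (RND), where the traffic ranges over an arbitrary polytope. To our knowledge, the only lower bound for the capped hose model was APX-hardness. For arbitrary polytopes, Olver and Shepherd~\cite{OS} derived hardness $\log^{1/4-\varepsilon}n$ from Andrews' theorem on buy-at-bulk network design~\cite{An}.

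We prove two results. The first is that mVPND is hard to approximate within $\log n/(\log\log n)^{O(1)}$, already with linear costs, unit edge costs and unit traffic bounds. Tree embeddings are therefore optimal, up to a power of $\log\log n$, for mVPND, for the capped hose model and for RND. The second is that, in the same setting, single-path routing can cost $\log n/(\log\log n)^{O(1)}$ times as much as multipath routing. Of the gaps between the four routing models compared in~\cite{GOS11}, this is the only one not determined there. It was known to be $O(\log n)$, and to be $\Omega(\log^{1/4-\varepsilon}n)$ for general polytopes under a complexity assumption. Without a mask it is at most~$2$.

\subsection*{Detailed description of the problems and results}

An instance of mVPND consists of a connected undirected graph $G=(V,E)$ with $n$ vertices, costs $c\in\RR_+^E$, a set $W\subseteq V$ of \textit{terminals} with bounds $b_v>0$, and a graph $H$ on $W$, the \textit{mask}. A demand vector $d\in\RR_+^{E(H)}$ is \textit{feasible} if $\sum_{u:\,uv\in E(H)}d_{uv}\le b_v$ for all $v\in W$. A solution specifies a $u$--$v$ path $P_{uv}$ in $G$ for each $uv\in E(H)$, and capacities $\gamma\in\RR_+^E$ such that
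\[
\gamma_e\ \ge \sum_{uv\in E(H):\ e\in P_{uv}} d_{uv}\qquad\text{for all $e\in E$ and all feasible $d$.}
\]
Its cost is $\sum_e c_e\gamma_e$, and $\OPT$ denotes the least cost. In a \textit{multipath} solution, each path $P_{uv}$ is replaced by a unit $u$--$v$ flow, which is still fixed before $d$ is known. We write $\OPT_{\rm mp}$ for the least cost of a multipath solution.

A complete mask gives VPND, and a complete bipartite mask gives the problem with senders and receivers. We call an instance \textit{plain} if all $c_e$ and all $b_v$ equal $1$ and $H$ is bipartite. Logarithms are to base~$2$.

\begin{theorem}\label{thm:hard}
The following hold for plain instances of mVPND.
\begin{enumerate}
\item[(a)] It is NP-hard to approximate $\OPT$ within any constant factor.
\item[(b)] Unless $\mathrm{NP}\subseteq\mathrm{DTIME}\bigl(N^{O((\log\log N)^{14})}\bigr)$, no polynomial time algorithm approximates $\OPT$ within $\log n/(\log\log n)^{21}$ for all large $n$.
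\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:gap}
There are plain instances with $n$ arbitrarily large for which
\[
\OPT\ \ge\ \frac{\log n}{(\log\log n)^{18}}\,\OPT_{\rm mp}.
\]
\end{theorem}

We have not optimized the exponents, and we do not know whether the powers of $\log\log n$ can be removed. Theorem~\ref{thm:hard} concerns fixed paths. The hardness results of Al-Najjar, Ben-Ameur and Leguay~\cite{ABL} are for a different problem, in which fractional routes are chosen after the demands are revealed.

We use the standard dual description of the capacities. A \textit{purchase} assigns an edge set $F_v\subseteq E$ to each terminal $v$, in such a way that $F_u\cup F_v$ contains a $u$--$v$ path for every $uv\in E(H)$.

\begin{lemma}\label{lem:konig}
In a plain instance, $\OPT$ is the minimum of $\sum_{v\in W}|F_v|$ over all purchases.
\end{lemma}

\begin{proof}
Fix the paths, and let $H_e$ be the subgraph of $H$ formed by the pairs whose path uses $e$. The least admissible $\gamma_e$ is the fractional matching number of $H_e$. By K\H{o}nig's theorem, this is the size of a minimum vertex cover of $H_e$. Putting $e$ into $F_v$ for each $v$ in such a cover gives a purchase of the same cost. Conversely, given a purchase, choose $P_{uv}\subseteq F_u\cup F_v$. Then $\{v:e\in F_v\}$ is a vertex cover of $H_e$.
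\end{proof}

Here is the plan of the proofs. Each terminal comes with $2m$ nearby vertices, its hubs, indexed by colors. In the intended purchases, a terminal connects to its hubs of a few colors, and adjacent terminals meet at a common hub. The difficulty is that an arbitrary purchase may let them meet anywhere. In the next three sections we build a network in which every purchase with somewhat fewer than $m$ edges per terminal can nevertheless be decoded into a choice of colors. We then show that it is hard to choose colors consistently, and we combine the two parts.

Composing a proof system with a covering gadget goes back to Lund and Yannakakis~\cite{LY}, and the use of many provers checked in pairs to Feige~\cite{Fe}. Soundness against lists of answers also appears in the work of Barto and Kozik~\cite{BK}. We need it for lists that are exponentially longer than the number of provers.

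\subsection*{The network}

Throughout, $\ell$ is a sufficiently large integer, $m=2^{\ell-1}$, and
\begin{gather*}
p=\frac1{200\ell},\qquad K=400\ell^2,\qquad w=4K,\qquad \tau=(\ell+1)w,\\
D=128\,\ell K^3\tau^2,\qquad L=\Bigl\lfloor\frac m{100\ell}\Bigr\rfloor .
\end{gather*}
Thus $\tau=O(\ell^3)$ and $D=O(\ell^{13})$. The set of \textit{colors} is $I=I_1\cup I_2$, where $I_1=\{1,\dots,m\}$ and $I_2=\{m+1,\dots,2m\}$. We identify the colors with the leaves of a complete binary tree of depth $\ell$. The vertices of this tree are called \textit{nodes}.

Let $\Lambda$ be a connected $\Delta$-regular multigraph whose random walk has all nontrivial eigenvalues in $[-\frac14,\frac14]$, with
\[
4\Delta^{m+\tau+1}\le |V(\Lambda)|\le 16\Delta^{m+\tau+1}.
\]
Here $\Delta$ is an absolute constant. A fixed power of the Gabber--Galil expander~\cite{GG}, with loops added, will do. Every ball of radius $m+\tau$ contains at most a quarter of $V(\Lambda)$.

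The graph $G_0$ has vertex set $V(\Lambda)^D$. Two distinct vertices are adjacent if they are equal or adjacent in each coordinate. Distance in $G_0$ is thus the maximum of the $D$ distances in $\Lambda$.

Consider the following experiment. Take a stationary random walk $\xi=(\xi_0,\xi_1,\dots)$ on $\Lambda$. Independently for each node $\nu$, take a uniform \textit{offset} $g_\nu\in\{0,\dots,w-1\}$. For a color $i$, let $s_i\le\tau-1$ be the sum of the offsets of the $\ell+1$ nodes on the path from the root to $i$. The \textit{outcome} of the experiment is $(\xi_{s_i})_{i\in I}$.

A \textit{seed} $\omega$ records the offsets and the first $\tau-1$ steps of the walk, including its start, in $D$ independent runs of this experiment. It is uniformly distributed on a finite set $\Omega$. The $D$ outcomes together form a \textit{word} $x(\omega)=(x_i)_{i\in I}$ with entries $x_i\in V(G_0)$. Let $X$ be the set of all words, and let $\mu$ be the distribution of $x(\omega)$. We have
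\begin{equation}\label{eq:diam}
\dist(x_i,x_j)\le\tau\qquad\text{for all $x\in X$ and $i,j\in I$,}
\end{equation}
and
\begin{equation}\label{eq:size}
|V(G_0)|\ge 2^m,\qquad \log|V(G_0)|+\log|\Omega|=O(m\ell^{13}\log\ell).
\end{equation}

\subsection*{Expansion}

We now define a random pair of words $(x,y)$. Let $U$ be a random set of nodes that contains all leaves, and contains each other node independently with probability $p$. Take a uniform seed $\omega$. Obtain $\omega'$ from it by resampling the offsets of the nodes in $U$, independently in each of the $D$ runs. The set $U$ is the same for all runs. Put $x=x(\omega)$ and $y=x(\omega')$. Both words have distribution $\mu$.

The goal of this section is to show that the step from $x$ to $y$ almost always leaves any set of words located in a ball of radius $m$.

\begin{lemma}\label{lem:expand}
Let $z\in V(G_0)$ and let $Y,Y'\subseteq\{x\in X:\dist(x_1,z)\le m\}$. Then
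\[
\Pr[x\in Y,\ y\in Y']\le m^{-2}\sqrt{\mu(Y)\mu(Y')}.
\]
\end{lemma}

We first treat a single run, working in the real $L^2$ space of the pair $(\xi,g)$. For a set $U$ of nodes, let $Q_U$ be the operator that averages over the offsets of the nodes in $U$. These operators are commuting orthogonal projections, and $Q_UQ_{U'}=Q_{U\cup U'}$. For $z\in V(\Lambda)$, let $P_z$ be the orthogonal projection onto the functions that depend only on the outcome and vanish when $\dist(\xi_{s_1},z)>m$.

\begin{lemma}\label{lem:onerun}
Let $U_1,\dots,U_K$ be sets of nodes, each containing all leaves. Suppose that fewer than $w/2$ nodes lie outside their union. Then, for every $z\in V(\Lambda)$,
\[
\|P_zQ_{U_K}P_z\cdots P_zQ_{U_1}P_z\|^2\le 1-\frac1{32K^2\tau^2}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ consist of the nodes of the union that have no proper ancestor in the union. Every root-to-leaf path meets $\Gamma$ exactly once. The proper ancestors of the nodes of $\Gamma$ are the inner nodes of a binary tree with leaf set $\Gamma$. There are $|\Gamma|-1$ of them and they lie outside the union, so $|\Gamma|\le w/2$.

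Let $\varphi$ be a unit vector in the range of $P_z$. Put $\psi=Q_\Gamma\varphi$ and $\eta=\|\varphi-\psi\|$. We first show that
\begin{equation}\label{eq:eta}
\eta\ge\frac1{4\tau}.
\end{equation}

Let $T$ be the shift of the walk, $(T\xi)_j=\xi_{j+1}$, which leaves the offsets unchanged. It preserves the measure. Let $B$ be the event that $g_\nu\le w-2$ for all $\nu\in\Gamma$. Then $\Pr[B]\ge1-|\Gamma|/w\ge\frac12$. Adding $1$ to the offsets in $\Gamma$ adds $1$ to every $s_i$, so on $B$ we have $\varphi(T\xi,g)=\varphi(\xi,g+\mathbf 1_\Gamma)$. Since $\psi$ does not depend on the offsets in $\Gamma$, it follows that, on $B$,
\[
\psi(T\xi,g)-\psi(\xi,g)=(\psi-\varphi)(T\xi,g)+(\varphi-\psi)(\xi,g+\mathbf 1_\Gamma).
\]
Each term on the right, restricted to $B$, has norm at most $\eta$. The left side is independent of $B$. Hence $\|\psi\circ T-\psi\|\le2\sqrt2\,\eta\le3\eta$, and therefore
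\begin{equation}\label{eq:shift}
\|\psi\circ T^\tau-\psi\|\le3\tau\eta .
\end{equation}

Now fix $g$ and write $\psi_g=\psi(\cdot,g)$. This function depends only on $\xi_0,\dots,\xi_{\tau-1}$. It vanishes unless $\dist(\xi_0,z)\le m+\tau$, an event of probability at most $\frac14$. By Cauchy--Schwarz, $(\EE\psi_g)^2\le\frac14\|\psi_g\|^2$. Define
\[
\psi^+(v)=\EE[\psi_g\mid\xi_{\tau-1}=v],\qquad \psi^-(v)=\EE[\psi_g\mid\xi_0=v].
\]
The Markov property and the eigenvalue bound give
\[
\langle\psi_g,\psi_g\circ T^\tau\rangle=\EE\bigl[\psi^+(\xi_{\tau-1})\psi^-(\xi_\tau)\bigr]
\le(\EE\psi_g)^2+\tfrac14\|\psi^+\|\,\|\psi^-\|\le\tfrac12\|\psi_g\|^2 .
\]
Averaging over $g$ yields $\|\psi\circ T^\tau-\psi\|\ge\|\psi\|$. With \eqref{eq:shift} we get $1\le\|\psi\|+\eta\le4\tau\eta$, which is \eqref{eq:eta}.

Next put $\varphi_0=\varphi$, and for $j=1,\dots,K$ put $\varphi_{2j-1}=Q_{U_j}\varphi_{2j-2}$ and $\varphi_{2j}=P_z\varphi_{2j-1}$. Let $\varepsilon=1-\|\varphi_{2K}\|^2$. Each step is an orthogonal projection, so $\sum_t\|\varphi_t-\varphi_{t-1}\|^2=\varepsilon$. Hence $\|\varphi-\varphi_t\|^2\le2K\varepsilon$ for all $t$. As $\varphi_{2j-1}$ lies in the range of $Q_{U_j}$, we obtain $\|\varphi-Q_{U_j}\varphi\|^2\le2K\varepsilon$. The projections $Q_{U_j}$ commute and $\Gamma\subseteq U_1\cup\dots\cup U_K$, so
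\[
\eta^2\le\|\varphi-Q_{U_1}\cdots Q_{U_K}\varphi\|^2\le\sum_{j=1}^K\|\varphi-Q_{U_j}\varphi\|^2\le2K^2\varepsilon .
\]
By \eqref{eq:eta}, $\varepsilon\ge1/(32K^2\tau^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Write $z=(z_1,\dots,z_D)$. On the $L^2$ space of $D$ independent runs, consider the self-adjoint operator
\[
M=\EE_U\bigotimes_{t=1}^D P_{z_t}Q_UP_{z_t}.
\]
The indicator of a single word is a product of indicators of outcomes. So $\mathbf 1_Y$ and $\mathbf 1_{Y'}$ lie in the range of $\bigotimes_tP_{z_t}$, and the probability in question equals $\langle\mathbf 1_Y,M\mathbf 1_{Y'}\rangle$. It suffices to show $\|M\|\le m^{-2}$.

With independent copies $U_1,\dots,U_K$ of $U$, we have
\[
\|M\|^K=\|M^K\|\le\EE\prod_{t=1}^D\|P_{z_t}Q_{U_K}P_{z_t}\cdots P_{z_t}Q_{U_1}P_{z_t}\|.
\]
The product is always at most $1$. There are fewer than $2^\ell$ inner nodes, so the probability that at least $w/2$ nodes avoid all the $U_j$ is at most
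\[
\bigl(2^\ell e^{-pK}\bigr)^{w/2}=\bigl(2^\ell e^{-2\ell}\bigr)^{2K}\le4^{-\ell K}.
\]
In all other cases, Lemma~\ref{lem:onerun} bounds the product by $\exp(-D/(64K^2\tau^2))=e^{-2\ell K}$. Thus $\|M\|^K\le2\cdot4^{-\ell K}$, and $\|M\|\le2\cdot4^{-\ell}\le m^{-2}$.
\end{proof}

\subsection*{Hub lists}

In both of our constructions, each terminal $v$ carries a word $x\in X$. It is a new vertex, joined to $G_0$ by the single edge $vx_1$. This defines the network $G$.

Given a purchase, call $v$ \textit{cheap} if $|F_v|\le L/3$. The \textit{hub list} of a cheap terminal consists of $x_1$ and all vertices of $G_0$ within distance $m$ of $x_1$ that are incident to an edge of $F_v$. It has at most $L$ elements.

\begin{lemma}\label{lem:meet}
If two cheap terminals are adjacent in the mask, then their hub lists intersect.
\end{lemma}

\begin{proof}
Let the terminals be $u$ and $v$, with words $x$ and $y$. All terminals have degree one in $G$, so $F_u\cup F_v$ contains a path in $G_0$ from $x_1$ to $y_1$. This path has at most $2L/3\le m$ edges. Let $z$ be the end of its longest initial segment inside $F_u$. Then $z$ is in the list of $u$. Either $z=y_1$ or the next edge lies in $F_v$, so $z$ is also in the list of $v$.
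\end{proof}

A \textit{list function} is a partial function $\Phi$ on $X$ such that $\Phi(x)$, where defined, is a set of at most $L$ vertices of $G_0$ within distance $m$ of $x_1$. Let $\err(\Phi)$ be the $\mu$-measure of the set where $\Phi$ is undefined.

The next lemma is the decoding step. Note that each of the two color sets in it depends on only one of the two list functions.

\begin{lemma}\label{lem:decode}
On a single probability space one can define, for every list function $\Phi$, random sets $A_1(\Phi)\subseteq I_1$ and $A_2(\Phi)\subseteq I_2$ of size at most $m/2$, with the following property. For any list functions $\Phi$ and $\Psi$, with probability at least $\frac9{10}-\err(\Phi)-\err(\Psi)$, there are words $\tilde x,\tilde y\in X$ such that
\begin{enumerate}
\item[(i)] $\Phi(\tilde x)$ and $\Psi(\tilde y)$ are defined and disjoint, and
\item[(ii)] $\tilde x_i=\tilde y_i$ for all $i\notin A_1(\Phi)\cup A_2(\Psi)$.
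\end{enumerate}
\end{lemma}

The words $x$ and $y$ of the previous section are likely to have disjoint lists, but they differ in almost every color. We will move them towards each other while keeping their lists disjoint. For this we use an inequality of Talagrand~\cite[Proposition~2.1.1]{Ta}. If $\pi$ is a product probability measure on a product of at most $m$ finite sets, then for every subset $Z$ and every $t\ge0$,
\begin{equation}\label{eq:tal}
\pi(Z)\cdot\pi\{y:\text{$y$ has Hamming distance at least $t$ from $Z$}\}\le e^{-t^2/m}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
Sample $U,\omega,\omega',x,y$ as in the previous section. Independently, sample a uniformly random map $h:V(G_0)\to\{1,\dots,m^3\}$. The \textit{$\Phi$-fingerprint} of a word is the image of its list under $h$, or a special symbol if the list is undefined. The number of possible fingerprints is at most
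\[
1+(m^3+1)^L\le2^{3\ell L}\le e^{m/32}.
\]
Call a color \textit{clean} if it has no proper ancestor in $U$. Let $J_1$ and $J_2$ be the sets of clean colors in $I_1$ and $I_2$.

Consider the words of $X$ that agree with $x$ outside $J_1$ and have the same $\Phi$-fingerprint as $x$. Let $\tilde x$ be one that disagrees with $y$ in the fewest colors, ties being broken by a fixed order. Put
\[
A_1(\Phi)=\{i\in I_1:\tilde x_i\ne y_i\}.
\]
Symmetrically, among the words that agree with $y$ outside $J_2$ and have the same $\Psi$-fingerprint as $y$, let $\tilde y$ be closest to $x$. Put
\[
A_2(\Psi)=\{i\in I_2:\tilde y_i\ne x_i\}.
\]
If one of these sets has more than $m/2$ elements, we say that it \textit{overflows} and replace it by the empty set. Since $\tilde y=y$ on $I_1$ and $\tilde x=x$ on $I_2$, property (ii) holds unless there is an overflow.

\smallskip
\textit{Overflows are rare.} The expected number of colors that are not clean is at most $2m\ell p=m/100$. So this number exceeds $m/4$ with probability at most $1/25$.

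Now condition on $U$, on $h$, on the walks, and on the offsets of all inner nodes in both seeds. Only the leaf offsets remain random, and they are independent in $\omega$ and $\omega'$. So the $4m$ entries of $x$ and $y$ are independent, and every combination of possible values of the $x_i$ is a word of $X$. For a clean color $i$, the entries $x_i$ and $y_i$ have the same distribution.

Condition also on the entries of $x$ outside $J_1$. The restrictions of $x$ and $y$ to $J_1$ are then independent samples of one product measure $\pi$. The $\Phi$-fingerprint divides the support of $\pi$ into at most $e^{m/32}$ classes. Summing \eqref{eq:tal} over these classes, with $t=m/4$, shows that $\tilde x$ and $y$ disagree in $m/4$ or more colors of $J_1$ with probability at most $e^{m/32}e^{-m/16}=e^{-m/32}$. The same argument applies to $\tilde y$. Hence an overflow has probability at most $1/25+2e^{-m/32}$.

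\smallskip
\textit{The lists are disjoint.} For $z\in V(G_0)$, let $Y_z$ and $Y'_z$ be the sets of words whose $\Phi$-list and $\Psi$-list, respectively, contain $z$. By Lemma~\ref{lem:expand} and Cauchy--Schwarz, the probability that $\Phi(x)$ and $\Psi(y)$ are defined and intersect is at most
\[
m^{-2}\sum_z\sqrt{\mu(Y_z)\mu(Y'_z)}\le L/m^2\le1/m .
\]
Two disjoint lists have intersecting images under $h$ with probability at most $L^2/m^3\le1/m$. So, except with probability $\err(\Phi)+\err(\Psi)+2/m$, the lists $\Phi(x)$ and $\Psi(y)$ are defined and have disjoint images. In that case the same is true of $\Phi(\tilde x)$ and $\Psi(\tilde y)$, because the fingerprints are unchanged. This gives~(i).

Finally, $1/25+2e^{-m/32}+2/m\le1/10$ for large $\ell$.
\end{proof}

\subsection*{List tests}

A \textit{label cover} instance is a bipartite graph with an alphabet $\Sigma$ and, for each edge, a set of allowed pairs of labels. We use the following form of the PCP theorem~\cite{ALMSS} and the parallel repetition theorem~\cite{Raz}. A 3SAT formula of size $N$ can be transformed, in time $N^{O(\ell)}$, into a label cover instance on a regular graph with $|\Sigma|=2^{O(\ell)}$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise, no labeling satisfies more than a fraction $m^{-7}$ of them. (For regularity, start from the clause--variable graph of 3SAT-5~\cite{Fe}, and take three copies of each clause and five of each variable before repeating.)

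Fix such an instance, and take $r=18\ell+1$ \textit{players}, numbered $1,\dots,r$.
\begin{itemize}
\item A \textit{question} $q$ assigns a label cover edge $e_{ab}$ to each unordered pair $ab$ of players. The smaller player holds the left end of $e_{ab}$, and the larger holds the right end.
\item A \textit{symbol} of player $a$ is a pair $\sigma=(a,\lambda)$, where $\lambda$ assigns a label $\lambda(b)\in\Sigma$ to each player $b\ne a$. The set $\mathcal S$ of all symbols has size $2^{O(\ell^2)}$.
\item An \textit{answer} to $q$ is a set of symbols $(a,\lambda_a)$, one for each player, such that $\lambda_a(b)$ and $\lambda_b(a)$ satisfy $e_{ab}$ for every pair $ab$.
\item A \textit{frame} $R$ names, for each pair $ab$, one of the two players as its \textit{mover}. It also gives two edges $e^0_{ab},e^1_{ab}$, possibly equal, that share the end held by the other player.
\item A \textit{test} is a pair $(R,o)$, where $R$ is a frame and $o\in\{0,1\}^r$. Its question $q(R,o)$ assigns to each pair $ab$ the edge $e_{ab}^{j}$, where $j$ is the entry of $o$ at the mover of $ab$.
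\end{itemize}
By regularity, in a uniformly random test the movers are independent and uniform, and given the movers and $o$, the question is uniform.

Suppose that sets $S(R),S(q)\subseteq\mathcal S$ are given for all frames and all questions. A test $(R,o)$ with question $q$ is \textit{passed} if $S(R)\cap S(q)$ contains an answer to $q$.

\begin{lemma}\label{lem:tests}
If the formula is satisfiable, there are sets of size at most $2r$ that pass all tests. If it is not, then sets of size at most $m$ pass fewer than half of the tests.
\end{lemma}

\begin{proof}
Given a satisfying labeling, let $S(q)$ be the answer that it induces, and let $S(R)=\bigcup_oS(q(R,o))$. For fixed $R$, the vertices held by player $a$ in $q(R,o)$ depend only on $o_a$. Hence $|S(R)|\le2r$.

Now suppose that sets of size at most $m$ pass at least half of the tests. We construct a labeling that satisfies more than a fraction $m^{-7}$ of the edges.

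Put $\delta=1/(32rm^2)$. For an ordered pair of players $(a,b)$, the \textit{$(a,b)$-line} through $q$ consists of the questions obtained by replacing $e_{ab}$ by any edge with the same end at $a$. These lines partition the questions. Let $\sigma$ be a symbol of player $a$. We call $b$ \textit{thin} for $(\sigma,q)$ if less than a fraction $\delta$ of the questions $q'$ on the $(a,b)$-line through $q$ have $\sigma\in S(q')$. Put
\[
Y_\sigma=\{q:\ \sigma\in S(q)\text{ and at least $9\ell$ players are thin for }(\sigma,q)\}.
\]
Let $\beta_\sigma$ be the fraction of all questions that lie in $Y_\sigma$, so that $\sum_\sigma\beta_\sigma\le m$. Let $\theta_\sigma(R)=\Pr_o[q(R,o)\in Y_\sigma]$. We claim that
\begin{equation}\label{eq:theta}
\EE_R\,\theta_\sigma(R)^2\le\frac{\beta_\sigma}{16m^2}.
\end{equation}

Take $R,o,o'$ independent and uniform, and put $q=q(R,o)$ and $q'=q(R,o')$. The left side of \eqref{eq:theta} is $\Pr[q,q'\in Y_\sigma]$. Call $b\ne a$ \textit{active} if $b$ is the mover of $ab$ and $o_b\ne o'_b$. Each $b$ is active with probability $\frac14$, independently of the other players and of $q$. So the probability that $q\in Y_\sigma$ and no thin player is active is at most $(3/4)^{9\ell}\beta_\sigma\le\beta_\sigma/(32m^2)$.

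Next fix $b$, and fix the movers, $o$ and $o'$ so that $b$ is active. Given $q'$ and the edges of $q$ at all pairs other than $ab$, the question $q$ is uniform on an $(a,b)$-line. On any such line, less than a fraction $\delta$ of the questions $q$ have both $\sigma\in S(q)$ and $b$ thin for $(\sigma,q)$. Thus
\[
\Pr[\,q,q'\in Y_\sigma,\ \text{$b$ is active and thin for }(\sigma,q)\,]\le\delta\beta_\sigma .
\]
Summing over $b$ adds at most $r\delta\beta_\sigma=\beta_\sigma/(32m^2)$. This proves \eqref{eq:theta}.

By Cauchy--Schwarz and \eqref{eq:theta}, the probability that a random test has $q(R,o)\in Y_\sigma$ for some $\sigma\in S(R)$ is at most
\[
\EE_R\sum_{\sigma\in S(R)}\theta_\sigma(R)\le\sqrt m\,\Bigl(\sum_\sigma\frac{\beta_\sigma}{16m^2}\Bigr)^{1/2}\le\frac14 .
\]
So, for at least a quarter of the questions $q$, the set $S(q)$ contains an answer $\{\sigma_1,\dots,\sigma_r\}$ with $q\notin Y_{\sigma_a}$ for all $a$. For such a question, the number of ordered pairs $(a,b)$ with $b$ thin for $(\sigma_a,q)$ is less than $9\ell r=\binom r2$. Hence there is a pair $a<b$ such that $b$ is not thin for $(\sigma_a,q)$ and $a$ is not thin for $(\sigma_b,q)$.

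By averaging, we can fix the pair $a<b$ and the edges at all other pairs so that this holds for at least a fraction $1/(2r^2)$ of the choices of $e_{ab}$. Each left vertex of the label cover graph now determines an $(a,b)$-line. Its \textit{candidates} are the labels $\lambda(b)$ of those symbols $(a,\lambda)$ that belong to $S(q')$ for at least a fraction $\delta$ of the questions $q'$ on this line. There are at most $m/\delta$ of them. Define the candidates of a right vertex in the same way from its $(b,a)$-line.

At least a fraction $1/(2r^2)$ of the edges can be satisfied by candidates of their two ends. Choosing a random candidate at each vertex that has one therefore satisfies an expected fraction of at least
\[
\frac1{2r^2}\Bigl(\frac\delta m\Bigr)^2=\frac1{2048\,r^4m^6}>m^{-7}.
\]
So the formula is satisfiable.
\end{proof}

To pass from symbols to colors we use a standard random code.

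\begin{lemma}\label{lem:code}
Let $\kappa=\lceil\log|\mathcal S|\rceil+2$. In time $2^{O(m\ell^2)}$ one can find nonempty sets $C(\sigma)\subseteq I_1$ of size at most $\kappa$, for $\sigma\in\mathcal S$, such that every $A\subseteq I_1$ with $|A|\le m/2$ contains $C(\sigma)$ for at most $m$ symbols $\sigma$.
\end{lemma}

\begin{proof}
Let each $C(\sigma)$ consist of $\kappa$ independent uniform elements of $I_1$. Count the pairs formed by a set $A$ of size at most $m/2$ and a set of $m$ symbols whose sets $C(\sigma)$ all lie in $A$. The expected number of such pairs is at most $2^m|\mathcal S|^m2^{-\kappa m}<1$. There are $2^{O(m\ell^2)}$ potential pairs, so the method of conditional expectations finds a choice with none in the stated time.
\end{proof}

For a set $S$ of symbols, put
\[
\col(S)=\bigcup_{\sigma\in S}\bigl(C(\sigma)\cup(m+C(\sigma))\bigr)\subseteq I.
\]
Each symbol is thus written twice, once in $I_1$ and once in $I_2$.

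\subsection*{Approximation}

We now prove Theorem~\ref{thm:hard}. For each test $(R,o)$ and each seed $\omega\in\Omega$, create a \textit{left} terminal of type $R$ and a \textit{right} terminal of type $q(R,o)$. Both carry the word $x(\omega)$ and are attached to $G_0$ as described above.

A left terminal of type $R$ with word $x$ and a right terminal of type $q$ with word $y$ are adjacent in the mask if and only if
\begin{itemize}
\item $q=q(R,o)$ for some $o$, and
\item for every answer $\alpha$ to $q$, there is a color $i\in\col(\alpha)$ with $x_i=y_i$.
\end{itemize}
The mask has no other edges. With unit costs and unit bounds, this is a plain instance.

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, then $\OPT=O(\ell^6)\,|W|$.
\end{lemma}

\begin{proof}
Take the sets $S(\cdot)$ from the first part of Lemma~\ref{lem:tests}. Let $v$ be a terminal with word $x$, and let $S$ be the set belonging to its type. Let $F_v$ consist of the edge $vx_1$ and a shortest path from $x_1$ to $x_i$ for each $i\in\col(S)$. By \eqref{eq:diam}, $|F_v|\le1+4r\kappa\tau=O(\ell^6)$.

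Consider adjacent terminals with types $R,q$ and words $x,y$. The set $S(R)\cap S(q)$ contains an answer $\alpha$ to $q$. By the definition of the mask, $x_i=y_i$ for some $i\in\col(\alpha)$, and both terminals are connected to this vertex. So we have a purchase, and Lemma~\ref{lem:konig} applies.
\end{proof}

\begin{lemma}\label{lem:no}
If the formula is not satisfiable, then $\OPT>L|W|/100$.
\end{lemma}

\begin{proof}
Suppose that some purchase costs at most $L|W|/100$. Each side has $|W|/2$ terminals, so on each side at most a fraction $3/50$ of the terminals are not cheap.

For each frame $R$, define a list function $\Phi_R$ as follows. If some cheap terminal has type $R$ and word $x$, fix one, and let $\Phi_R(x)$ be its hub list. Otherwise leave $\Phi_R(x)$ undefined. Define $\Psi_q$ for each question $q$ in the same way. On each side the terminals are indexed by all pairs of a test and a seed. Therefore, on average over the tests,
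\[
\EE\bigl[\err(\Phi_R)+\err(\Psi_{q(R,o)})\bigr]\le\tfrac6{50}.
\]
Using the random sets of Lemma~\ref{lem:decode}, put
\[
S(R)=\{\sigma:C(\sigma)\subseteq A_1(\Phi_R)\},\qquad
S(q)=\{\sigma:m+C(\sigma)\subseteq A_2(\Psi_q)\}.
\]
By Lemma~\ref{lem:code}, all these sets have size at most $m$.

Fix a test $(R,o)$ with question $q$. Suppose that words $\tilde x,\tilde y$ as in Lemma~\ref{lem:decode} exist for $\Phi_R$ and $\Psi_q$. Then a cheap terminal of type $R$ with word $\tilde x$ and a cheap terminal of type $q$ with word $\tilde y$ have disjoint hub lists. By Lemma~\ref{lem:meet} they are not adjacent in the mask. So there is an answer $\alpha$ to $q$ such that $\tilde x$ and $\tilde y$ differ in every color of $\col(\alpha)$. By property (ii),
\[
\col(\alpha)\subseteq A_1(\Phi_R)\cup A_2(\Psi_q).
\]
The part of this inclusion in $I_1$ gives $\alpha\subseteq S(R)$, and the part in $I_2$ gives $\alpha\subseteq S(q)$. Thus the test is passed.

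The expected fraction of passed tests is therefore at least $\frac9{10}-\frac6{50}>\frac12$. This contradicts Lemma~\ref{lem:tests}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Lemmas~\ref{lem:yes} and~\ref{lem:no} separate the two cases by a factor $\Omega(L/\ell^6)=\Omega(m/\ell^7)$. There are $N^{O(\ell^3)}$ tests, and each question has $2^{O(\ell^3)}$ potential answers. By \eqref{eq:size} and Lemma~\ref{lem:code}, both $n$ and the time needed to build the instance are at most
\[
N^{O(\ell^3)}\cdot2^{O(m\ell^{13}\log\ell)}.
\]

For (a), take $\ell$ to be a large constant. The reduction is then polynomial, and the factor $\Omega(m/\ell^7)$ is as large as we wish.

For (b), let $m$ be the least power of two with $m\ge\log N$. The size and the running time are then $N^{O((\log\log N)^{14})}$. Moreover $\log n=O(m\ell^{13}\log\ell)$, while $n\ge2^m$ gives $\log\log n\ge\ell-1$. Hence
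\[
\frac{\log n}{(\log\log n)^{21}}=O\Bigl(\frac{m\log\ell}{\ell^8}\Bigr)=o\Bigl(\frac m{\ell^7}\Bigr).
\]
A polynomial time algorithm with this approximation factor would therefore decide 3SAT in time $N^{O((\log\log N)^{14})}$.
\end{proof}

A plain instance is a capped hose instance whose pair bounds are all $0$ or $1$. It is also an RND instance whose demand polytope is a bipartite matching polytope. So Theorem~\ref{thm:hard} holds for both of these problems.

\subsection*{Multipath routings}

The same network gives the gap between single-path and multipath routing, without any complexity assumption.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For each seed $\omega$, create one left and one right terminal with word $x(\omega)$. Join a left and a right terminal in the mask if their words agree in at least $m$ of the $2m$ colors.

We first bound $\OPT_{\rm mp}$. For a terminal $v$ with word $x$, fix a shortest path from $v$ to $x_i$ for each color $i$. Let $\rho_v(e)$ be $1/m$ times the number of these paths that use $e$. By \eqref{eq:diam}, $\sum_e\rho_v(e)\le2(\tau+1)$. For each mask edge $uv$, choose $m$ colors in which the two words agree. For each of them, send $1/m$ units from $u$ to $v$ inside the union of the two paths of that color. This unit flow puts at most $\rho_u(e)+\rho_v(e)$ on each edge $e$. A feasible demand vector thus loads $e$ by at most
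\[
\sum_{uv\in E(H)}d_{uv}\bigl(\rho_u(e)+\rho_v(e)\bigr)\le\sum_{v\in W}\rho_v(e).
\]
Hence $\OPT_{\rm mp}\le2(\tau+1)|W|$.

Now suppose that some purchase costs at most $L|W|/100$. As in the proof of Lemma~\ref{lem:no}, the cheap terminals on the two sides define list functions $\Phi$ and $\Psi$ with $\err(\Phi),\err(\Psi)\le3/50$. Lemma~\ref{lem:decode} then yields a cheap left terminal and a cheap right terminal whose hub lists are disjoint and whose words differ in at most $m$ colors. These terminals are adjacent, contrary to Lemma~\ref{lem:meet}. So $\OPT>L|W|/100$.

The ratio $\OPT/\OPT_{\rm mp}$ is therefore $\Omega(m/\ell^4)$. By \eqref{eq:size}, we have $\log n=O(m\ell^{13}\log\ell)$ and $\log\log n\ge\ell-1$. So the ratio exceeds $\log n/(\log\log n)^{18}$ for all large $\ell$.
\end{proof}

\end{document}
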